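\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Semiconvexity and free boundary regularity \\ for degenerate obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def \div {\mathrm{div}}
\def \dist {\mathrm{dist}}
\def \tr {\mathrm{tr}}
\def \conv {\mathrm{conv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FB}{\mathfrak{F}}
\newcommand{\Z}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We develop a free boundary regularity theory for the degenerate obstacle problem $\Delta_p u=\chi_{\{u>0\}}$, for $p>4$ and in any dimension. Outside a closed set of Hausdorff dimension strictly less than $n-1$, the free boundary obeys Caffarelli's alternative: either it is a $C^{1,\alpha}$ hypersurface near the point, or the contact set is thin there, at a power rate. Near all these points the flux $|\nabla u|^{p-2}\nabla u$ is Lipschitz, so $u$ has the optimal regularity $C^{1,\frac1{p-1}}$. The main estimate says that a solution which is uniformly close to a convex function has Hessian bounded from below. No monotonicity formula is used.

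\medskip
\noindent{\sc keywords}: obstacle problem, $p$-Laplacian, free boundary regularity, semiconvexity.

\tableofcontents
\end{abstract}

\section{Introduction}

Let $\Omega$ be an open subset of $\R^n$, $n\ge2$, and let $p>2$. In \cite{LQT}, Leit\~ao, de Queiroz and Teixeira studied minimizers of the functionals
$$
\mathcal J_\gamma(v)=\int_\Omega\left(|\nabla v|^p+\lambda_+(v^+)^\gamma+\lambda_-(v^-)^\gamma+f(X)v\right)dX,\qquad 0\le\gamma\le1 .
$$
This article concerns the endpoint $\gamma=1$, with one phase and $f=0$. After a normalization, a minimizer is a weak solution of
\begin{equation}\label{eq}
\Delta_pu:=\div\left(|\nabla u|^{p-2}\nabla u\right)=\chi_{\{u>0\}},\qquad u\ge0\quad\text{in }\Omega .
\end{equation}
We write $\Z=\{u=0\}$ for the contact set, $\FB=\partial\{u>0\}\cap\Omega$ for the free boundary, and $p'=p/(p-1)$. The equation is invariant under the scaling
$$
u_{X,r}(Y):=r^{-p'}u(X+rY).
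$$
A \textit{blow-up} at $X\in\FB$ is a locally uniform limit of $u_{X,r}$ along a sequence $r\to0$.

\medskip

For $p=2$ the free boundary is described by Caffarelli's theorem \cite{C77,C98}. Every blow-up is convex, and at each point of $\FB$ either the free boundary is smooth or $\Z$ has zero density. The convexity comes from the fact that the second derivatives $\partial_{ee}u$ are harmonic and bounded in $\{u>0\}$.

For $p>2$ neither property survives. The operator degenerates along the entire free boundary, where $D^2u$ is unbounded. Karp, Kilpel\"ainen, Petrosyan and Shahgholian \cite{KKPS} found the growth rate $r^{p'}$ and proved that $\FB$ is porous, and Lee and Shahgholian \cite{LS} proved that it has locally finite $\mathcal H^{n-1}$ measure. Edquist and Lindgren \cite{EL} treated a two-phase version for $p$ near $2$. For nonzero obstacles see \cite{ALS,FKR}. For $0<\gamma<p$, growth and measure estimates are obtained in \cite{AU}. For $\gamma=0$, smoothness of the regular part goes back to \cite{DP}, and the singular set was recently estimated in \cite{DNY}. We are not aware of a counterpart of Caffarelli's alternative for \eqref{eq} in higher dimensions.

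The regularity of $u$ itself is also unsettled. The exponent in \cite[Theorem 1.1]{LQT} is capped by the unknown H\"older exponent of gradients of $p$-harmonic functions. For $\gamma=1$ one expects $C^{1,\frac1{p-1}}$. This is an instance of the $C^{p'}$ conjecture, which is known in the plane \cite{ATU}, for $p$ near $2$ \cite{LL} and for large $p$ \cite{MWZ}.

\medskip

Our first result addresses both questions. Let
$$
\mathcal E:=\{X\in\FB:\text{ no blow-up of $u$ at $X$ is convex}\}.
$$

\begin{theorem}[Free boundary regularity]\label{thm1}
Let $p>4$ and let $u$ solve \eqref{eq}. Then $\mathcal E$ is relatively closed in $\Omega$, and
$$
\dim_{\mathcal H}\mathcal E\le n-1-\epsilon\qquad\text{for some }\epsilon=\epsilon(n,p)>0 .
$$
For every $X_0\in\FB\setminus\mathcal E$ there are $r_0,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] In $B_{r_0}(X_0)$, the function $u+C|X|^2$ is convex, $|\nabla u|^{p-2}\nabla u$ is Lipschitz, and $u\in C^{1,\frac1{p-1}}$.
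\item[(b)] At every $X\in\FB\cap B_{r_0}(X_0)$, exactly one of the following holds:
\begin{enumerate}
\item[(i)] near $X$, the set $\Z$ is the subgraph of a $C^{1,\alpha}$ function, for some $\alpha>0$;
\item[(ii)] for all $r\le r_0$, the set $\Z\cap B_r(X)$ lies in a slab of width $Cr^{2-\frac2p}$.
\end{enumerate}
\end{enumerate}
\end{theorem}

The set $\FB\setminus\mathcal E$ includes singular points of every dimension. For instance, it contains all points with a blow-up of the form $c\,(x_1^2+\dots+x_k^2)^{p'/2}$, $1\le k\le n$. In case (ii) we get $|\Z\cap B_r(X)|\le Cr^{n+1-2/p}$. This power rate has no analogue in Caffarelli's argument for $p=2$, which yields a logarithmic modulus; compare \cite{FS}. The exponent in (a) is optimal, as the solution $(x_n^+)^{p'}/p'$ shows.

\medskip

Theorem \ref{thm1} rests on the following estimate, which replaces the harmonicity of $\partial_{ee}u$.

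\begin{theorem}[Semiconvexity]\label{thm2}
Let $p>4$ and $\Lambda>0$. There are $\eta,C>0$, depending only on $n$, $p$ and $\Lambda$, with the following property. Suppose that $u\le\Lambda$ solves \eqref{eq} in $B_2$ and that
$$
\|u-\phi\|_{L^\infty(B_1)}\le\eta\qquad\text{for some convex function }\phi .
$$
Then $u+|X|^2$ is convex in $B_{1/2}$, and $|\nabla u|^{p-2}\nabla u$ is $C$-Lipschitz in $B_{1/2}$.
\end{theorem}

Since $p'<2$, a constant lower bound for $D^2u$ improves under the natural scaling. Thus almost convexity at one scale forces all nearby blow-ups to be convex. At infinity this gives a rigidity statement.

\begin{corollary}\label{cor}
Let $p>4$ and let $u$ solve \eqref{eq} in $\R^n$. If $u_{0,R}$ converges locally uniformly to a convex function along a sequence $R\to\infty$, then $u$ is convex.
\end{corollary}

We should say what is not proved here. We do not show that $\mathcal E$ is empty, so the full analogue of Caffarelli's theorem remains open. The range $2<p\le4$ and the two-phase problem are not covered. Part (a) is a statement near $\FB\setminus\mathcal E$ and does not settle the $C^{p'}$ conjecture.

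\medskip

Let us comment on the proof of Theorem \ref{thm2}. We maximize the failure of Jensen's inequality for $u$ over all probability measures, penalized by a concave function of the variance. This is in the tradition of Korevaar's concavity principle \cite{K}, the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}, and the Ishii--Lions argument \cite{IL}. In the classical convexity arguments the gradients at the contact points coincide. Here they differ, and they may be close to zero. The new point is that, for $p>4$, the square roots of the relevant coefficients of the linearized operator are strictly convex along the affine span of these gradients (Lemma \ref{l.jensen}). The right-hand side of \eqref{eq} then produces a favorable term exactly where the equation degenerates. Elsewhere, the concavity of the penalization takes over.

To pass from semiconvexity to the alternative we follow the geometric scheme of \cite{C77} and the boundary Harnack argument of \cite{AtC}. To bound $\mathcal E$ we use a local gradient estimate of Modica type \cite{M,CGS}, together with a measure estimate modelled on \cite{P}.

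\medskip

Section \ref{s.pre} collects known estimates and the convexity lemma. Theorem \ref{thm2} and Corollary \ref{cor} are proved in Section \ref{s.semi}. Section \ref{s.alt} contains the proof of parts (a) and (b) of Theorem \ref{thm1}, and the dimension of $\mathcal E$ is estimated in Section \ref{s.size}.

\section{Preliminaries and auxiliary tools}\label{s.pre}

From now on $m:=p-2>2$, and
$$
A(\xi):=|\xi|^mI+m|\xi|^{m-2}\xi\otimes\xi,\qquad \tr A(\xi)=N|\xi|^m,\qquad N:=n+m .
$$
For a symmetric matrix $M$ we write $M[h]=Mh\cdot h$. A solution of \eqref{eq} is smooth in the open set $\{\nabla u\ne0\}\subset\{u>0\}$, and there
\begin{equation}\label{nondiv}
\tr\left(A(\nabla u)D^2u\right)=1 .
\end{equation}

\begin{theorem}[Basic estimates]\label{t.basic}
Let $u$ solve \eqref{eq}. The following hold with constants depending only on $n$ and $p$, and in (1) also on $R'$, $R$ and $\sup_{B_R}u$.
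\begin{enumerate}
\item[(1)] \cite{DB,To} If $B_R\subset\Omega$ and $R'<R$, then $\|u\|_{C^{1,\beta}(\overline B_{R'})}\le C$ for some $\beta\in(0,1)$.
\item[(2)] \cite{Se} If $B_4\subset\Omega$, then $\sup_{B_3}u\le C(u(0)+1)$.
\item[(3)] \cite{KKPS} If $u(Y)>0$ and $\overline B_r(Y)\subset\Omega$, then $\sup_{B_r(Y)}u\ge c_0r^{p'}$.
\end{enumerate}
\end{theorem}

If $u$ solves \eqref{eq} in $B_4$ and $u(0)=0$, then
\begin{equation}\label{gradbound}
|\nabla u|^p\le Cu\quad\text{in }B_2 .
\end{equation}
Indeed, let $r=u(X)^{1/p'}$. If $0<r\le1/2$, apply (2) and (1) to $u_{X,r}$. If $r>1/2$, apply them to $u$.

\begin{lemma}\label{l.touch}
If $u(W)>0$ and a $C^2$ function $\phi$ touches $u$ from above at $W$, then $\nabla u(W)\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\nabla u(W)=0$. After adding $|X-W|^4$ to $\phi$, the contact is strict. Since $p>2$, we have $\Delta_p\phi<1=\Delta_pu$ in a small ball about $W$. On its boundary $u\le\phi-\varepsilon$ for some $\varepsilon>0$. By the comparison principle this also holds at $W$, a contradiction.
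\end{proof}

The next lemma is the main reason for the restriction $p>4$.

\begin{lemma}[A strict Jensen inequality]\label{l.jensen}
Let $E\subset\R^n$ be a subspace, let $\bar\xi\in\R^n$, and let $z$ be the projection of $\bar\xi$ on $E^\perp$. Let $e\in E^\perp$ be a unit vector that is parallel or orthogonal to $z$, and set $s(\xi)=\sqrt{A(\xi)[e]}$. Suppose that $\xi_i\in\bar\xi+E$ and $\lambda_i>0$ satisfy
$$
\sum\lambda_i=1,\quad\sum\lambda_i\xi_i=\bar\xi,\quad\sum\lambda_i|\xi_i-\bar\xi|^2=\kappa^2>0,\quad|\xi_i-\bar\xi|\le\delta .
$$
Then, for some $c=c(p)>0$,
$$
\sum\lambda_is(\xi_i)\ge s(\bar\xi)+c\,\frac{\kappa^2}{(|\bar\xi|+\delta)^2}\,(|\bar\xi|+\kappa)^{m/2}.
$$
\end{lemma}

\begin{proof}
For $\xi\in\bar\xi+E$ put $t=|\xi-z|$, $\rho=|\xi|$ and $a=\frac m2-1>0$. Then $s=\rho^a(\rho^2+b|z|^2)^{1/2}$ with $b\in\{0,m\}$. This is a $C^1$ function of $\xi$ that depends only on $t$. Set
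$$
x=\frac{t^2}{\rho^2}\in[0,1],\qquad Z=b(1-x),\qquad y=\frac1{1+Z}\in\Big[\frac1{1+m},1\Big].
$$
Differentiating in $t$, we find
$$
\frac{s'}{t}=\frac s{\rho^2}(a+y),\qquad
s''=\frac s{\rho^2}\Big\{y(1-xy)+ay\big[1+ax+axZ-Z(2x-1)\big]\Big\}.
$$
For $x\le\frac12$ the square bracket is at least $1$. For $x\ge\frac12$ it is at least $1+\frac a2-\frac m8\ge\frac12$, because $(1-x)(2x-1)\le\frac18$. Hence $D^2s\ge c|\xi|^{m/2-2}I$ along $\bar\xi+E$, away from $\xi=0$.

Put $d_i=|\xi_i-\bar\xi|$. Since $\frac m2-2>-1$, Taylor's formula gives
$$
\sum\lambda_is(\xi_i)-s(\bar\xi)\ge c\sum\lambda_id_i^2(|\bar\xi|+d_i)^{\frac m2-2}
\ge\frac c{(|\bar\xi|+\delta)^2}\sum\lambda_id_i^2(|\bar\xi|+d_i)^{\frac m2}.
$$
The indices with $d_i\ge\kappa/2$ contribute at least $3\kappa^2/4$ to $\sum\lambda_id_i^2$, and the lemma follows.
\end{proof}

Finally we recall a boundary Harnack principle.

\begin{theorem}[Fabes--Jerison--Kenig \cite{FJK}]\label{t.FJK}
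Let $D$ be a Lipschitz domain with $0\in\partial D$. Let $a(X)$ be a symmetric matrix whose eigenvalues are comparable to a Muckenhoupt $A_2$ weight. Let $h_1,h_2$ be positive weak solutions of $\div(a\nabla h)=0$ in $D\cap B_r$ that vanish continuously on $\partial D\cap B_r$. Then $h_1/h_2$ is H\"older continuous in $\overline D$ near $0$.
\end{theorem}

\section{Semiconvexity estimates}\label{s.semi}

For a probability measure $\pi$ on a closed ball, define its barycenter, its variance and its convexity defect by
$$
W(\pi)=\int X\,d\pi,\qquad V(\pi)=\int|X-W(\pi)|^2d\pi,\qquad D(\pi)=u(W(\pi))-\int u\,d\pi .
$$
We improve the exponent in an inequality of the form $D\le CV^{\gamma/2}$ until it reaches $\gamma=2$. In this section $\gamma$ denotes that exponent.

\begin{proposition}[Improvement of convexity]\label{p.main}
Let $\frac12\le r'<r\le1$ and $\Lambda\ge1$. Let $1<\gamma_0<\gamma\le2$ satisfy
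\begin{equation}\label{exp}
\gamma>\frac32,\qquad\gamma<\gamma_0+\frac12,\qquad2\gamma-2<\gamma_0\Big(1+\frac1p\Big).
\end{equation}
There is $\eta>0$, depending only on these parameters, $n$ and $p$, with the following property. Suppose that $u$ solves \eqref{eq} in $B_2$, that $|\nabla u|\le\Lambda$ in $\overline B_r$, and that
$$
D(\pi)\le\min\big\{\eta,\ \Lambda V(\pi)^{\gamma_0/2}\big\}\quad\text{for all $\pi$ on }\overline B_r .
$$
Then $D(\pi)\le\frac2\gamma V(\pi)^{\gamma/2}$ for all $\pi$ on $\overline B_{r'}$.
\end{proposition}

\begin{proof}
Fix $\sigma\in(0,\frac14)$, to be chosen in Step 2 in terms of $\gamma_0,\gamma,p$. The constants $c,C$ below do not depend on $\eta$ or $u$. Define
$$
\psi(t)=\int_0^t\frac{s^{\gamma/2-1}}{1+s^{\sigma/2}}\,ds,\qquad T(X)=(|X|-r')_+^{1/\sigma}.
$$
For $0<t\le1$,
\begin{equation}\label{psi}
\tfrac12t^{\gamma/2}\le t\psi'(t)\le\psi(t)\le\tfrac2\gamma t^{\gamma/2},\qquad-\psi''(t)\ge\tfrac\sigma8\,t^{\frac{\gamma+\sigma}2-2}.
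\end{equation}
It suffices to show that
$$
\Phi(\pi):=D(\pi)-\psi(V(\pi))-T(W(\pi))\le0\quad\text{for all $\pi$ on }\overline B_r .
$$
Suppose not. By weak-$*$ compactness, $\Phi$ attains a positive maximum at some $\pi$. Write $W,V,D$ for the quantities associated with $\pi$, and set
$$
L=\sqrt V>0,\qquad\mu=2\psi'(V),\qquad\kappa=\mu L,\qquad\tau=L^{\gamma_0-4\sigma}.
$$
Since $\psi(V)+T(W)<D\le\min\{\eta,\Lambda L^{\gamma_0}\}$, we have $L^\gamma\le2\eta$ and $|W|\le r'+\eta^\sigma$. Moreover
\begin{equation}\label{Tbound}
1\le L^{\gamma-2}\le\mu\le2L^{\gamma-2},\qquad|\nabla T(W)|+|D^2T(W)|\le CT(W)^{1-2\sigma}\le C\tau .
\end{equation}
We shall reach a contradiction when $\eta$, and hence $L$, is small.

\medskip
\noindent\textit{Step 1: the contact paraboloid.}
By the concavity of $\psi$, the measure $\pi$ minimizes $\int(u+\frac\mu2|X-W|^2)\,d\pi'$ among measures $\pi'$ with barycenter $W$. The point $W$ is interior, so the convex envelope of the integrand has a supporting affine function $\ell$ at $W$. Thus
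$$
U:=u+\tfrac\mu2|X-W|^2-\ell\ \ge0\ \text{ in }\overline B_r,\qquad U=0\ \text{ on the support of }\pi .
$$
For every $\pi'$ we have
\begin{equation}\label{DU}
D(\pi')=U(W(\pi'))-\int U\,d\pi'+\tfrac\mu2V(\pi').
\end{equation}
In particular $U(W)\le D$. By \eqref{DU} and Carath\'eodory's theorem, we may replace $\pi$ by a finitely supported measure on $\{U=0\}$ with the same $W$, $V$ and $D$. So let $\pi=\sum\lambda_i\delta_{X_i}$, with $\lambda_i>0$ and with at least two points $X_i$, all distinct.

\medskip
\noindent\textit{Step 2: size of the support.}
Fix $i$, let $s=|X_i-W|$, and let $\pi'=\frac12(\delta_W+\delta_{X_i})$. By \eqref{DU}, $D(\pi')\ge\frac\mu8s^2-\frac12D$. Since $D(\pi')\le\eta$, we get $s^2\le12\eta$. Hence $X_i\in B_r$ if $\eta$ is small.

Next, $\Phi(\pi')\le\Phi(\pi)\le D$ and $T(W(\pi'))\le C(T(W)+s^{1/\sigma})$. With $t=s^2/4$, this yields
\begin{equation}\label{tail}
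\tfrac\mu2t-\psi(t)\le C\big(D+s^{1/\sigma}\big).
\end{equation}
Suppose that $t\ge4V$. The left side of \eqref{tail} equals $\int_0^t(\psi'(V)-\psi')$, so it is at least $-\psi(V)+\frac t2\big(\psi'(V)-\psi'(t/2)\big)$. By \eqref{psi},
$$
\psi'(V)-\psi'(t/2)\ge\max\big\{\psi'(V)-\psi'(2V),\ \psi'(t/4)-\psi'(t/2)\big\}\ge c\big(\mu L^\sigma+s^{\gamma+\sigma-2}\big).
$$
Since $s$ is small, the term $s^{1/\sigma}$ in \eqref{tail} can be absorbed, and $\mu L^\sigma s^2\le CD$. If $t<4V$, the same bound follows from $\mu V\le2\psi(V)\le2D$. Therefore
\begin{equation}\label{delta}
\kappa\le\mu\max_i|X_i-W|\le\delta:=C_0L^{\frac{\gamma+\gamma_0-2-\sigma}2}
\end{equation}
for a suitable constant $C_0$.

Define $R_*>0$ by $R_*^{\,p}=\delta^2/(\mu L^\sigma)$, so that $R_*$ is comparable to $L^{(\gamma_0-2\sigma)/p}$. We claim that, if $\sigma$ is small, then as $L\to0$
\begin{equation}\label{small}
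\mu(L^{-\sigma}\delta)^m=o(1),\qquad\tau\delta^2=o(L^\sigma\kappa^3),\qquad\tau R_*=o(\kappa^2).
\end{equation}
Each quantity is comparable to a power of $L$. At $\sigma=0$, the three conditions on the exponents read
$$
\gamma-2+\tfrac m2(\gamma+\gamma_0-2)>0,\qquad2\gamma_0+\gamma-2>3\gamma-3,\qquad\gamma_0+\tfrac{\gamma_0}p>2\gamma-2 .
$$
They follow from \eqref{exp}, $\gamma_0>1$ and $m>2$. We fix $\sigma$ so that \eqref{small} holds. In particular $\tau=o(\kappa)$.

\medskip
\noindent\textit{Step 3: first and second variations.}
Let $\bar\xi=\nabla\ell$. Since $U$ has an interior minimum at $X_i$,
$$
\xi_i:=\nabla u(X_i)=\bar\xi-\mu(X_i-W).
$$
These vectors are distinct, have mean $\bar\xi$ and variance $\kappa^2$, and satisfy $|\xi_i-\bar\xi|\le\delta$. Put
$$
R=|\bar\xi|+\delta\le C,\qquad\varrho=|\bar\xi|+\kappa,\qquad\mathcal I=\{i:\xi_i\ne0\}\ne\emptyset .
$$
For $i\in\mathcal I$, the function $u$ is smooth near $X_i$. With $A_i=A(\xi_i)$ and $M_i=D^2U(X_i)$, equation \eqref{nondiv} gives
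\begin{equation}\label{budget}
M_i\ge0,\qquad\tr(A_iM_i)=1+\mu N|\xi_i|^m .
\end{equation}
Let $\Psi(t)=\frac\mu2t-\psi(t)$, a convex function with minimum at $t=V$. By \eqref{DU},
\begin{equation}\label{PhiU}
\Phi(\pi')=(U-T)(W(\pi'))-\int U\,d\pi'+\Psi(V(\pi')).
\end{equation}
Move one point $X_i$, $i\in\mathcal I$, to $X_i+h/\lambda_i$. The maximality of $\pi$ shows that, for small $h$,
$$
(U-T)(W+h)\le(U-T)(W)+\lambda_iU(X_i+h/\lambda_i).
$$
Hence a $C^2$ function touches $u$ from above at $W$, and
$$
\xi_W:=\nabla u(W)=\bar\xi+\nabla T(W).
$$
Since $u(W)\ge D>0$, Lemma \ref{l.touch} gives $\xi_W\ne0$. So $u$ is smooth near $W$, and $\mathcal N:=D^2(U-T)(W)$ satisfies
\begin{equation}\label{atW}
\tr\big(A(\xi_W)\mathcal N\big)\ge1+\mu N|\xi_W|^m-C\tau R^m .
\end{equation}

Now consider the measures $\sum(\lambda_i+t\nu_i)\delta_{X_i+th_i}$, where $\sum\nu_i=0$ and $h_i=0$ for $i\notin\mathcal I$. We have $\nabla(U-T)(W)=0$, $\Psi'(V)=0$ and $U(X_i)=|\nabla U(X_i)|=0$. Thus the second variation of \eqref{PhiU} at $t=0$ gives
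\begin{equation}\label{second}
\mathcal N[\dot W]+\Psi''(V)\dot V^2\le\sum_{i\in\mathcal I}\lambda_iM_i[h_i],\qquad\dot W=\sum\lambda_ih_i+\sum\nu_iX_i .
\end{equation}
The vector $\sum\nu_iX_i$ can be any element of $E:=\mathrm{span}\{X_i-W\}$. Let $\Pi$ be the orthogonal projection onto $E^\perp$.

\medskip
\noindent\textit{Step 4: the directions in $E$.}
Define
$$
F=\frac{\kappa^2}{R^2}\Big(\frac R{R_*}\Big)^p=\frac{L^\sigma\mu\kappa^2}{\delta^2}R^m\quad\text{if }|\bar\xi|\ge2\delta,\qquad F=0\quad\text{otherwise}.
$$
We claim that
\begin{equation}\label{flip}
\sum_{i\in\mathcal I}\lambda_i|\xi_i|^m\,\tr\big((I-\Pi)M_i\big)\ge cF .
\end{equation}
We may assume $|\bar\xi|\ge2\delta$, so that $|\xi_i|\ge R/3$ for all $i$. Take $h_i=X_i-W$ and $\nu_i=0$ in \eqref{second}. Then $\dot W=0$ and $\dot V=2V$. By \eqref{psi} and \eqref{delta},
$$
c\,\mu L^{2+\sigma}\le\sum\lambda_iM_i[X_i-W]\le\frac{\delta^2}{\mu^2}\sum\lambda_i\tr\big((I-\Pi)M_i\big),
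$$
and \eqref{flip} follows.

\medskip
\noindent\textit{Step 5: the directions in $E^\perp$.}
Let $\{e_j\}$ be an orthonormal basis of $E^\perp$ whose members are parallel or orthogonal to $\Pi\bar\xi$. (If $E=\R^n$, the sums over $j$ below are empty.) For $\xi\in\bar\xi+E$, the matrix $\Pi A(\xi)\Pi$ is diagonal in this basis, with entries $s_j(\xi)^2=A(\xi)[e_j]$. For $i\in\mathcal I$ set
$$
h_i^j=\frac{A_ie_j}{s_j(\xi_i)},\qquad B_i=A_i-\sum_jh_i^j\otimes h_i^j .
$$
Then $\Pi h_i^j=s_j(\xi_i)e_j$ and $B_ie_j=0$. For $v\in E$ we have $B_i[v]=\min_{e\in E^\perp}A_i[v+e]\ge|\xi_i|^m|v|^2$. Hence $B_i\ge|\xi_i|^m(I-\Pi)$.

Let $\bar s_j=\sum_i\lambda_is_j(\xi_i)>0$; an index with $\xi_i=0$ contributes nothing to this sum. For $v\in\R^n$ define
$$
h_i(v)=\sum_j\frac{v\cdot e_j}{\bar s_j}\,h_i^j,\qquad S[v]=\sum_{i\in\mathcal I}\lambda_iM_i[h_i(v)].
$$
Then $S=\Pi S\Pi\ge0$ and $v-\sum\lambda_ih_i(v)\in E$. We can therefore choose $\nu_i$ so that $\dot W=v$ in \eqref{second}, which gives $\mathcal N\le S$. By \eqref{budget} and \eqref{flip},
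\begin{equation}\label{Sbound}
\sum_j\bar s_j^2S[e_j]=\sum_{i\in\mathcal I}\lambda_i\tr\big((A_i-B_i)M_i\big)\le1+\mu N\sum_i\lambda_i|\xi_i|^m-cF .
\end{equation}

Next we claim that, for suitable $c$ and $C$,
\begin{equation}\label{theta}
\Pi A(\xi_W)\Pi\le\vartheta\sum_j\bar s_j^2\,e_j\otimes e_j,\qquad\vartheta:=1+C\frac\tau\varrho-c\frac{\kappa^2}{R^2}\in\Big[\frac12,2\Big].
\end{equation}
Let $v\in E^\perp$ be a unit vector and $a=\sqrt{A(\bar\xi)[v]}$, which is comparable to $|\bar\xi|^{m/2}$. The numbers $s_j(\bar\xi)$ are also comparable to $|\bar\xi|^{m/2}$. So Lemma \ref{l.jensen} yields
$$
\Big(\sum_j\bar s_j^2(v\cdot e_j)^2\Big)^{1/2}\ge a+g,\qquad g:=c\,\frac{\kappa^2}{R^2}\varrho^{m/2}.
$$
On the other hand $|\xi_W-\bar\xi|\le C\tau\le\varrho$, whence
$$
\sqrt{A(\xi_W)[v]}\le a+g',\qquad g':=C\,\frac\tau\varrho\,\varrho^{m/2}.
$$
If $g'\le g$, we use $a+g\le C\varrho^{m/2}$ to get $(a+g')/(a+g)\le1+C\tau/\varrho-c\kappa^2/R^2$. By \eqref{small}, the case $g'>g$ can only occur when $|\bar\xi|\ge2\delta$. Then $a\ge c\varrho^{m/2}$ and $\kappa^2/R^2\le C\tau/\varrho$, so the same bound holds with a larger $C$. Squaring proves \eqref{theta}.

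\medskip
\noindent\textit{Step 6: conclusion.}
Since $\mathcal N\le S$ and $S=\Pi S\Pi\ge0$, the inequalities \eqref{atW}, \eqref{theta} and \eqref{Sbound} give
$$
1+\mu N|\xi_W|^m-C\tau R^m\le\vartheta\Big(1+\mu N\sum_i\lambda_i|\xi_i|^m-cF\Big).
$$
By Taylor's formula,
$$
\sum_i\lambda_i|\xi_i|^m\le|\bar\xi|^m+C\kappa^2R^{m-2},\qquad|\xi_W|^m\ge|\bar\xi|^m-C\tau R^{m-1}.
$$
Using also $\mu\ge1$ and $\varrho\le R\le C$, we arrive at
\begin{equation}\label{final}
\frac{\kappa^2}{R^2}+F\le C\Big(\frac\tau\varrho+\frac\tau\varrho\,\mu R^m+\mu\kappa^2R^{m-2}\Big).
\end{equation}
We check with \eqref{small} that each term on the right is $o(1)$ times the left side.

Suppose that $|\bar\xi|<2\delta$. Then $R\le3\delta$, so $\mu R^m=o(1)$ and $\tau/\varrho\le\tau/\kappa=o(\kappa^2/R^2)$. All three terms are $o(\kappa^2/R^2)$.

Suppose that $|\bar\xi|\ge2\delta$. Then $\varrho\ge\frac23R$. For the first two terms we have
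$$
\frac\tau R=\frac{\tau R_*}{\kappa^2}\cdot\frac{\kappa^2}{R^2}\cdot\frac R{R_*}=o\Big(\frac{\kappa^2}{R^2}+F\Big),\qquad
\tau\mu R^{m-1}=\frac{\tau\delta^2}{L^\sigma\kappa^2R}\,F=o(F).
$$
If $R\le L^{-\sigma}\delta$, the third term equals $\mu R^m\cdot\kappa^2/R^2=o(\kappa^2/R^2)$. Otherwise it equals $F\delta^2/(L^\sigma R^2)\le L^\sigma F$.

Thus \eqref{final} is false when $\eta$ is small, and the proof is complete.
\end{proof}

\medskip

\noindent\textit{Proof of Theorem \ref{thm2}.}
The hypothesis and Jensen's inequality give $D(\pi)\le2\eta$ for all $\pi$ on $\overline B_1$. By Theorem \ref{t.basic}(1) and Taylor's formula at $W(\pi)$, we also have $D(\pi)\le CV(\pi)^{(1+\beta)/2}$. Set
$$
\gamma_0=1+\beta,\qquad\gamma_{j+1}=1+\gamma_j/2 .
$$
This sequence increases to $2$, and each pair $(\gamma_j,\gamma_{j+1})$ satisfies \eqref{exp}. Let $J$ be the first index with $\gamma_J>2p/(p+1)$. Then the pair $(\gamma_J,2)$ satisfies \eqref{exp} too. Apply Proposition \ref{p.main} $J+1$ times, with radii decreasing from $1$ to $\frac12$. If $\eta$ is small, we obtain $D(\pi)\le V(\pi)$ for all $\pi$ on $\overline B_{1/2}$. This says that $u+|X|^2$ is convex in $B_{1/2}$.

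In $\{\nabla u\ne0\}\cap B_{1/2}$, the matrix $M=D^2u+2I$ is nonnegative. By \eqref{nondiv}, $|\nabla u|^m\tr M\le\tr(A(\nabla u)M)=1+2N|\nabla u|^m$. Hence
\begin{equation}\label{hess}
|\nabla u|^m|D^2u|\le C\quad\text{in }\{\nabla u\ne0\}\cap B_{1/2}.
\end{equation}
So the continuous field $|\nabla u|^m\nabla u$ has bounded derivative on the open set where it does not vanish. It is therefore Lipschitz in $B_{1/2}$. \qed

\medskip

\noindent\textit{Proof of Corollary \ref{cor}.}
Theorem \ref{thm2} applies to $u_{0,R}$ for all large $R$ in the sequence. It shows that $u+R^{p'-2}|X|^2$ is convex in $B_{R/2}$. Let $R\to\infty$. \qed

\section{The free boundary alternative}\label{s.alt}

In this section we prove parts (a) and (b) of Theorem \ref{thm1}. By Theorem \ref{t.basic}(2), there is a universal bound in $B_2$ for all rescalings $u_{X,r}$ with $X\in\FB$ and $B_{4r}(X)\subset\Omega$. Let $\eta_*=\eta_*(n,p)$ be the corresponding constant in Theorem \ref{thm2}.

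Suppose that one such rescaling at $X_0\in\FB$ is $\eta_*$-close in $B_1$ to a convex function. This is the case if $X_0\notin\mathcal E$. Replacing $u$ by that rescaling, we may assume that $X_0=0$ and that
\begin{equation}\label{semi}
u+|X|^2\text{ is convex, and }|\nabla u|^m\nabla u\text{ is Lipschitz, in }B_{1/2}.
\end{equation}
Since $|\xi-\xi'|^{p-1}\le C\big||\xi|^m\xi-|\xi'|^m\xi'\big|$, part (a) follows. For $X\in\FB\cap B_{1/2}$ and small $r$, the function $u_{X,r}+r^{2-p'}|Y|^2$ is convex on any fixed ball, so every blow-up at $X$ is convex. This proves that $\mathcal E$ is closed. It also shows that
\begin{equation}\label{Echar}
\begin{array}{c}
\text{if $X\in\mathcal E$ and $B_{4r}(X)\subset\Omega$, then $u_{X,r}$ is not}\\
\text{$\eta_*$-close in $B_1$ to any convex function.}
\end{array}
\end{equation}

For the rest of the section we assume \eqref{semi}, and we set $\theta=1-\frac2p$. Note that $(1+\theta)p'=2$. All points below lie in $B_{1/4}$, and all radii are small.

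\begin{lemma}[Almost convexity of the contact set]\label{l.hull}
There is $C_1=C_1(n,p)$ such that, if $K\subset\Z$ lies in a closed ball of radius $r$ and $B_{C_1r^{1+\theta}}(Y)\subset\conv K$, then $Y\in\Z$.
\end{lemma}

\begin{proof}
Each point of $\conv K$ is the barycenter of a measure on $K$ with variance at most $r^2$. By \eqref{semi}, $u\le r^2$ on $\conv K$. If $u(Y)>0$, Theorem \ref{t.basic}(3) gives $c_0C_1^{p'}r^2\le r^2$, which is false for large $C_1$.
\end{proof}

\begin{lemma}[Thickness gives a Lipschitz graph]\label{l.lip}
There is $C_2=C_2(n,p)$ with the following property. If $X\in\FB$ and, for some $r$, the set $\Z\cap B_r(X)$ lies in no slab of width $C_2r^{1+\theta}$, then $\Z$ is the subgraph of a Lipschitz function near $X$.
\end{lemma}

\begin{proof}
By John's ellipsoid theorem, $\conv(\Z\cap B_r(X))$ contains a ball of radius $c(n)C_2r^{1+\theta}$. By Lemma \ref{l.hull}, if $C_2$ is large, then
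$$
B_\varrho(Y)\subset\Z\cap B_r(X),\qquad\varrho=Mr^{1+\theta},
$$
for some $Y$, where $M$ can be made as large as we wish.

Fix $X'\in\Z\cap B_r(X)$ and put $Y_t=X'+t(Y-X')$. Suppose that $B_{t\varrho_j}(Y_t)\subset\Z$ for $t=2^{-j}$ and some $\varrho_j\le\varrho$. Apply Lemma \ref{l.hull} to the union of this ball and $\{X'\}$, which lies in $\overline B_{3\cdot2^{-j}r}(X')$. We get $B_{t\varrho_{j+1}}(Y_t)\subset\Z$ for all $t\in[2^{-j-1},2^{-j}]$, where
$$
\varrho_{j+1}=\varrho_j-2C_13^{1+\theta}2^{-j\theta}r^{1+\theta}.
$$
Starting from $\varrho_0=\varrho$, we have $\varrho_j\ge\varrho/2$ for all $j$ if $M$ is large. Consequently, for every $X'\in\Z\cap B_{\varrho/4}(X)$,
$$
X'+t\,B_{\varrho/4}(Y-X)\subset\Z\qquad\text{for }0<t\le1 .
$$
Also $|Y-X|\ge\varrho$, since $X\in\FB$. This uniform cone condition proves the lemma.
\end{proof}

\begin{lemma}[Lipschitz implies $C^{1,\alpha}$]\label{l.C1a}
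If $\Z$ is the subgraph of a Lipschitz function near $X\in\FB$, then that function is $C^{1,\alpha}$ near $X$, for some $\alpha>0$.
\end{lemma}

\begin{proof}
Let the graph be taken in the direction $e_n$. Constants may now depend on its Lipschitz norm. There are a neighborhood $\mathcal C$ of $e_n$ in the unit sphere and a constant $C_3\ge1$ with the following property. If $Y\notin\Z$ is near $X$ and $d=\dist(Y,\Z)$, then $Y-C_3d\,e\in\Z$ for all $e\in\mathcal C$.

Apply Theorem \ref{t.basic}(3) in $B_{cd}(Y-\frac d2e_n)$, with $c$ small. We find a point $Y'=Y-te$, with $e\in\mathcal C$ and $0<t\le d$, at which $u(Y')\ge cd^{p'}$. This point lies on the segment from $Y$ to $Y-C_3d\,e\in\Z$. By \eqref{semi}, $u(Y')\le u(Y)+C_3^2d^2$. Since $p'<2$, it follows that $u(Y)\ge cd^{p'}$ for small $d$. Using \eqref{semi} again, for every $e\in\mathcal C$,
$$
0=u(Y-C_3d\,e)\ge u(Y)-C_3d\,\partial_eu(Y)-C_3^2d^2 .
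$$
Together with the Lipschitz bound on the flux, this gives
\begin{equation}\label{gradcomp}
c\,d^{\frac1{p-1}}\le\partial_eu(Y)\le|\nabla u(Y)|\le Cd^{\frac1{p-1}}\qquad\text{for }e\in\mathcal C .
\end{equation}

So, near $X$, the functions $\partial_eu$, $e\in\mathcal C$, are positive solutions of $\div(A(\nabla u)\nabla h)=0$ in $\{u>0\}$ that vanish continuously on $\FB$. By \eqref{gradcomp}, the eigenvalues of $A(\nabla u)$ are comparable to the power $\frac{p-2}{p-1}\in(0,1)$ of the distance to a Lipschitz graph. This is an $A_2$ weight. By \eqref{hess}, the functions $\partial_eu$ have finite weighted energy.

Theorem \ref{t.FJK} shows that $\partial_eu/\partial_nu$ is H\"older continuous up to $\FB$ for $e\in\mathcal C$, and hence for all $e$ by linearity. Therefore the level sets $\{u=\varepsilon\}$ are graphs with uniformly bounded $C^{1,\alpha}$ norms near $X$. They converge to $\FB$ as $\varepsilon\to0$, which proves the lemma.
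\end{proof}

By Lemmas \ref{l.lip} and \ref{l.C1a}, if (ii) fails at $X$ then (i) holds. The two cases exclude each other because $2-\frac2p>1$. Undoing the rescaling, we obtain part (b) of Theorem \ref{thm1}.

\section{Gradient bounds and the size of the exceptional set}\label{s.size}

It remains to estimate the dimension of $\mathcal E$. In the three lemmas below, $u$ solves \eqref{eq} in $B_4$ and $0\in\FB$. Constants depend only on $n$ and $p$. In $\{u>0\}$ we set
$$
v=(p'u)^{1/p'},\qquad\mathbf a=|\nabla v|^m\nabla v,\qquad G=|\nabla v|^p .
$$
By \eqref{gradbound}, $G\le C$ in $B_2\cap\{u>0\}$. So $v$, extended by zero, is Lipschitz in $B_2$. Since $|\nabla u|^m\nabla u=v\,\mathbf a$, we have
$$
\div\,\mathbf a=\frac{1-G}v\quad\text{in }\{v>0\}.
$$
Where $G>0$, consider the operator
$$
\mathcal L\phi=\div\big(A(\nabla v)\nabla\phi\big)+\frac pv\,\mathbf a\cdot\nabla\phi .
$$
We have $D\mathbf a=A(\nabla v)D^2v$ and $A(\nabla v)\nabla G=p\,(D\mathbf a)\mathbf a$. Taking the divergence of the latter identity gives
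\begin{equation}\label{bochner}
\mathcal LG=p\,\tr\big((D\mathbf a)^2\big)+\frac{pG(G-1)}{v^2}\ge p|\nabla v|^{2m}|D^2v|^2+\frac{pG(G-1)}{v^2}.
\end{equation}

\begin{lemma}[Local Modica estimate]\label{l.modica}
There are $s\in(0,1)$ and $C$ such that $G\le1+Cv^s$ in $B_1\cap\{v>0\}$.
\end{lemma}

\begin{proof}
Let $\zeta=C_0(|X|-1)_+^4$, with $C_0=\sup_{B_2}G$. We work at points of $B_2$ where $G\ge1$. Since $A(\nabla v)\nabla v=(p-1)\mathbf a$, we have $|\mathcal L(v^{\pm s})|\le Cs\,v^{\pm s-2}$ for $0<s<1$. Fix $s$ so small that $Cs\le1$. Since $|\nabla\zeta|\le C\sqrt\zeta$, we also have
$$
|\mathcal L\zeta|\le C\Big(1+|D^2v|+\frac{\sqrt\zeta}v\Big)\le p|D^2v|^2+\frac\zeta{v^2}+C' .
$$
Choose $C''$ so that $C'v^2\le C''v^s$ in $B_2$. For $\varepsilon>0$ put
$$
\Theta=G-1-\zeta-C''v^s-\varepsilon v^{-s}.
$$
This function is negative near $\partial B_2$ and near $\{v=0\}$. If it is positive somewhere, it has a positive interior maximum. At that point $G>1$, and by \eqref{bochner},
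$$
0\ge v^2\mathcal L\Theta\ge p(G-1)-\zeta-2C''v^s-\varepsilon v^{-s}>0,
$$
a contradiction. Hence $\Theta\le0$, and we let $\varepsilon\to0$.
\end{proof}

\begin{lemma}[Carleson estimate]\label{l.carleson}
There is $r_1>0$ such that
$$
\int_{B_r\cap\{v>0\}}\frac{|1-G|}v\,dX\le Cr^{n-1}\qquad\text{for }r\le r_1 .
$$
\end{lemma}

\begin{proof}
Let $0\le\phi\le1$ be a cutoff supported in $B_{2r}$, with $\phi=1$ in $B_r$ and $|\nabla\phi|\le C/r$. Put $Q(t)=t^{-1}\int_{\{0<v<t\}}\phi$. Testing \eqref{eq} with $\phi/\max\{v,t\}$ gives
\begin{equation}\label{test}
Q(t)+\int_{\{v\ge t\}}\frac{1-G}v\,\phi=-\int_{\{v>0\}}\min\{v/t,1\}\,\mathbf a\cdot\nabla\phi\le Cr^{n-1}.
\end{equation}
In $B_{2r}$ we have $v\le Cr$. By Lemma \ref{l.modica} and a dyadic decomposition in $v$, for $t\ge\varepsilon>0$,
\begin{equation}\label{neg}
\int_{\{v\ge t\}}\frac{(G-1)^+}v\,\phi\le C\int_{\{v\ge t\}}v^{s-1}\phi\le Cr^s\sup_{t'\ge\varepsilon}Q(t').
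\end{equation}
The supremum is finite. If $r_1$ is small, \eqref{test} and \eqref{neg} show that it is at most $Cr^{n-1}$. Then \eqref{neg} bounds the integral of $(G-1)^+/v$, and \eqref{test} bounds the integral of $(1-G)^+/v$. Let $t=\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{l.compact}
There is $c_*>0$ such that, if
$$
\int_{B_2\cap\{v\ge c_*\}}\frac{|1-G|}v\,dX\le c_*,
$$
then $u$ is $\eta_*$-close in $B_1$ to a convex function.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $c_*\to0$. By Theorem \ref{t.basic}, a subsequence converges in $C^1(\overline B_2)$. The limit $u$ satisfies $\Delta_pu=1$ and $G=1$ in $B_2\cap\{u>0\}$, and it suffices to show that it is convex.

By \eqref{bochner}, $v$ agrees with an affine function $\ell$ on each component of $B_2\cap\{v>0\}$. That component is open and closed in the convex set $B_2\cap\{\ell>0\}$, so the two sets coincide. Hence $v$ is the supremum of $0$ and of these affine functions. Thus $v$ is convex, and so is $u=v^{p'}/p'$.
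\end{proof}

\medskip

\noindent\textit{End of the proof of Theorem \ref{thm1}.}
Return to a solution in $\Omega$. Fix $X_0\in\mathcal E$ and a radius $r\le c\,\dist(X_0,\partial\Omega)$, with $c=c(n,p)$ small. Let $r_j=2^{-j}r$. For $j\ge1$ choose a maximal $r_j$-separated subset of $\mathcal E\cap B_r(X_0)$, and let $N_j$ be its cardinality.

Let $X$ be a point of the $j$-th set. By \eqref{Echar} and Lemma \ref{l.compact} applied to $u_{X,r_j}$,
$$
\int_{B_{2r_j}(X)\cap\{c_*r_j\le v\le Cr_j\}}\frac{|1-G|}v\,dX\ge c_*r_j^{n-1}.
$$
Here we used that $v\le Cr_j$ in $B_{2r_j}(X)$. As $j$ and $X$ vary, these domains of integration have bounded overlap and lie in $B_{2r}(X_0)$. The rescaled Lemma \ref{l.carleson} therefore gives
$$
\sum_{j\ge1}N_j2^{-j(n-1)}\le C .
$$
Hence there is an integer $J=J(n,p)$ such that $N_j2^{-j(n-1)}\le\frac14$ for some $1\le j\le J$. Put $\epsilon=1/J$. Then $\mathcal E\cap B_r(X_0)$ is covered by $N_j$ balls of radius $r_j\le r/2$, centered in $\mathcal E$, with
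$$
N_j\,r_j^{\,n-1-\epsilon}\le\tfrac12\,r^{\,n-1-\epsilon}.
$$
We repeat this construction in each new ball. After $k$ rounds, the radii are at most $2^{-k}r$, and the sum of their powers $n-1-\epsilon$ is at most $2^{-k}r^{n-1-\epsilon}$. Thus $\mathcal H^{n-1-\epsilon}(\mathcal E\cap B_r(X_0))=0$, and the proof of Theorem \ref{thm1} is complete. \qed

\end{document}
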